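# Counting Congruence Lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H$ be a simple Lie group of real rank at least two, and let $L_H(x,\delta)$ be the number of conjugacy classes of congruence lattices in $H$ of covolume at most $x$, defined over number fields of degree at most $\delta$. We prove that $\log L_H(x,\delta)$ has order $(\log x)^2/\log(2+\frac{\log x}{\delta})$ for all $\delta\ge2$. For $\delta\le(\log x)^{\rho}$ we prove that it is asymptotic to $\gamma(\log x)^2/\log\frac{\log x}{\delta}$. Here $\rho\ge\sqrt2-1$ is explicit and $\gamma$ is the subgroup growth constant of Goldfeld, Lubotzky and Pyber. For real groups of type $G_2$, $F_4$ and $E_8$ the results count all lattices. No hypothesis on zeros of $L$-functions is used.

## §0. Introduction

Let $\Phi$ be an irreducible root system of rank $r$ and Coxeter number $h$. Put
$$R=\frac h2,\qquad \rho=\sqrt{R(R+1)}-R,\qquad \gamma=\frac{\rho^2}{4R^2}.$$
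Thus $\sqrt2-1\le\rho<\frac12$. Let $H$ be the group of real points of a simply connected real group of type $\Phi$, or the group of complex points of a simply connected complex group of type $\Phi$. We assume that $H$ has real rank at least two, and we fix a Haar measure on it.

Let $k$ be a number field with ring of finite adèles $\mathbb A_f$. Let $G$ be a simply connected $k$-group of type $\Phi$, with $G(k_{v_1})\cong H$ at one archimedean place $v_1$ and $G(k_v)$ compact at the others. For every compact open subgroup $K$ of $G(\mathbb A_f)$, the group $G(k)\cap K$ is a lattice in $H$. We call such a lattice a *congruence lattice*. Its adjoint trace field is $k$, and we call $[k:\mathbb Q]$ its *degree*.

The counting of these groups began with the subgroups of one fixed arithmetic group $\Gamma$. Write $C_n(\Gamma)$ for the number of its congruence subgroups of index at most $n$. Lubotzky [Lu] found the order of magnitude of $\log C_n(\Gamma)$. Goldfeld, Lubotzky and Pyber [GLP] found the constant for $SL_2$ and conjectured it for Chevalley groups. The general upper bound is due to Lubotzky and Nikolov [LN].

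**Theorem 1** ([GLP], [LN]). *Assume the generalized Riemann hypothesis. If $\Gamma$ is an infinite arithmetic subgroup of a simply connected group of type $\Phi$ over a number field, then*
$$\log C_n(\Gamma)\sim\gamma\,\frac{(\log n)^2}{\log\log n}.$$

A proof of the required Riemann hypothesis has recently been announced (see [ERH]). We do not use it.

The geometric aim behind Theorem 1 was to count all lattices in $H$, that is, to count locally symmetric spaces by volume. It was conjectured in [BGLM] and [GLNP] that the logarithm of the number of lattices of covolume at most $x$ is again asymptotic to $\gamma(\log x)^2/\log\log x$. Belolipetsky and Lubotzky [BL1] disproved this. Using class field towers, they found $x^{c\log x}$ lattices, with degrees of order $\log x$. They later proved the conjecture for non-uniform lattices, whose degree is at most two, in most groups $H$ [BL2].

We show that these two answers are the ends of a single law. Define
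$$L_H(x,\delta)=\#\{\text{conjugacy classes of congruence lattices of covolume}\le x\text{ and degree}\le\delta\}.$$

**Theorem 2.** *As $x\to\infty$, uniformly for $2\le\delta\le(\log x)^\rho$,*
$$\log L_H(x,\delta)=(\gamma+o(1))\,\frac{(\log x)^2}{\log\big(\frac{\log x}{\delta}\big)}.$$

For $\delta=(\log x)^\kappa$ with $0<\kappa\le\rho$, the conjectured constant $\gamma$ is therefore replaced by $\gamma/(1-\kappa)$. The conjectured asymptotic holds for congruence lattices of degree at most $\delta$ precisely when $\delta=(\log x)^{o(1)}$.

The lower bound comes from cyclotomic fields. The construction in [GLP] uses many primes $p\equiv1\pmod q$. These primes split completely in every subfield of $\mathbb Q(\zeta_q)$. Over such a field each of them can be used many times, and the discriminant costs almost nothing.

**Theorem 3.**

**(a)** *For all large $x$ and all $\delta\ge2$,*
$$\log L_H(x,\delta)\asymp\frac{(\log x)^2}{\log\big(2+\frac{\log x}{\delta}\big)},$$
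*with constants depending only on $H$.*

**(b)** *The upper bound of Theorem 2 holds whenever $\frac{\log x}{\delta}\to\infty$.*

The lower bounds in Theorems 2 and 3 are attained by torsion-free lattices, so they also count manifolds. The upper bounds rest on a form of Theorem 1 that is uniform in the field. It is sharp in every degree.

**Theorem 4.** *Let $G$ be the simply connected Chevalley group of type $\Phi$. As $\frac{\log n}{d}\to\infty$,*
$$\max_{[k:\mathbb Q]=d}\ \log C_n(G(\mathcal O_k))=(\gamma+o(1))\,\frac{(\log n)^2}{\log\big(\frac{\log n}{d}\big)}.$$

**Corollary 5.** *If $H$ is a real group of type $G_2$, $F_4$ or $E_8$, of real rank at least two, then Theorems 2 and 3 hold with all lattices in place of congruence lattices.*

**Corollary 6.** *All but a proportion $x^{-c\log x}$ of the classes of congruence lattices of covolume at most $x$ have degree at least $c\log x$, and are defined over fields of root discriminant at most $C$. Here $c,C>0$ depend only on $H$.*

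Two questions are left open. We do not determine the leading constant for $\delta=(\log x)^\kappa$ with $\kappa>\rho$. Also, when $G$ has a non-trivial centre, there are arithmetic lattices not contained in $G(k)$, and we do not count them. Their number depends on the torsion in class groups (see [BL2]).

The plan of the upper bound, a reduction to an extremal problem for abelian groups, is that of [GLP] and [LN]. We carry it out afresh, with every estimate uniform in $k$, in $G$ and in the parahoric subgroups.

After the preliminaries in §1, we find the necessary primes in §2 and prove the lower bounds in §3 and §4. In §5 we prove a local volume inequality. In §6 we reduce the upper bound to abelian groups, and in §7 we solve the abelian problem. The proofs are completed in §8.

## §1. Preliminaries and notation

The letters $c,C$ denote positive constants depending only on $\Phi$, or on $H$ and its measure. They may change from line to line, and "bounded" means at most $C$. We write $N=\log x$, and $D_k$ for the absolute discriminant of $k$. We shall use
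$$\dim G=r(h+1),\qquad |\Phi^+|=Rr,\qquad \rho^2+2R\rho=R.$$

For a finite place $v$ of $k$, let $\mathcal O_v$ be the valuation ring and $\mathbb F_v$ the residue field, of order $q_v$. A *principal* subgroup of $G(\mathbb A_f)$ is a compact open subgroup $P=\prod P_v$ with every $P_v$ parahoric. Let $M_v$ be the connected reductive $\mathbb F_v$-group attached to $P_v$ [Ti]. The map $P_v\to M_v(\mathbb F_v)$ is onto, and its kernel is pro-$p$, where $v\mid p$. For an open subgroup $K$ of $P$ put
$$w(K)=[P:K]\prod_v e_v,\qquad e_v=\frac{q_v^{(\dim G+\dim M_v)/2}}{|M_v(\mathbb F_v)|}.$$
When $G(k\otimes\mathbb R)$ is not compact, strong approximation shows that $K\mapsto G(k)\cap K$ is injective and preserves indices.

**Lemma 1.1.** *Let $[k:\mathbb Q]\le d$.*

**(i)** *We have $e_v\ge1$, and $e_v\ge cq_v^{1/2}$ if $P_v$ is not hyperspecial. The product of the $e_v$ over the hyperspecial places is at most $C^d$.*

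**(ii)** *A congruence lattice $G(k)\cap K$ with $K\le P$ has covolume at least $c^dD_k^{\dim G/2}w(K)$.*

**(iii)** *Suppose that $G$ becomes an inner form over $l$, where $[l:k]\le2$. Suppose that $P_v$ is hyperspecial at the places unramified in $l$, except perhaps at one place above $2$. Then $G(k)\cap P$ has covolume at most $(2^dD_l)^C$.*

*Proof.* By Prasad's formula [Pr], the covolume of $G(k)\cap P$ is a constant times
$$D_k^{\dim G/2}\,(\mathrm N\mathfrak d_{l/k})^{s/2}\,c_\Phi^{[k:\mathbb Q]}\prod_v e'_v .$$
Here $l/k$ is the extension of degree at most $3$ attached to the quasi-split inner form of $G$, and $\mathfrak d_{l/k}$ is its discriminant. The integer $s$ depends on the type. The factor $e'_v>1$ is defined like $e_v$, with $\dim G$ replaced by $\dim\mathcal M_v$. Here $\mathcal M_v$ is the reductive quotient of Prasad's special parahoric in the quasi-split form.

The difference $\dim G-\dim\mathcal M_v$ is $0$ if $v$ is unramified in $l$. It is $s$ at a place with quadratic ramification, and $2s$ at a place with cubic ramification. In all cases it is at most $s\cdot\mathrm{ord}_v\mathfrak d_{l/k}$. This gives (ii) and $e_v\ge1$.

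Always $cq_v^{\dim M_v}\le|M_v(\mathbb F_v)|\le Cq_v^{\dim M_v}$. At a hyperspecial place $e_v\le(1-q_v^{-2})^{-r}$, and at any other place $\dim M_v<\dim G$. The rest of (i), and (iii), follow. ∎

Fix $m$, depending only on $\Phi$, such that every $G$ embeds in $GL_m$ over $k$. We also take $m$ so large that every connected reductive group of rank at most $r$ over an algebraically closed field embeds in $GL_m$ as a subvariety of bounded degree. This is possible since there are finitely many root data. After a change of basis at each $v$, we have $P_v\le GL_m(\mathcal O_v)$.

**Lemma 1.2.** *If $[k:\mathbb Q]\le d$, every closed subgroup of $\prod_{v\mid p}GL_m(\mathcal O_v)$ is generated by $Cd$ elements.*

*Proof.* The congruence subgroup of level $p^2$ is uniform of dimension at most $m^2d$, so its closed subgroups need at most $m^2d$ generators [DDMS]. The quotient by it has a Sylow $p$-subgroup of order at most $p^{2m^2d}$. For $\ell\ne p$, an $\ell$-subgroup of $GL_m(\overline{\mathbb F}_p)$ is monomial, so it needs at most $2m$ generators. Finally, a finite group whose Sylow subgroups are $u$-generated is $(u+1)$-generated [Gu]. ∎

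**Lemma 1.3.** *Let a finite group $Q$ act on a finite abelian group $B$ of rank $b$, with kernel $Q_0$. Suppose that $Q/Q_0$ is $u$-generated. Let $n$ be the part of $|Q_0^{\rm ab}|$ composed of primes dividing $|B|$. Then $|Z^1(Q,B)|\le|B|^un^b$.*

*Proof.* A cocycle restricts to one of at most $n^b$ homomorphisms $Q_0\to B$. A cocycle vanishing on $Q_0$ is determined by its values on generators of $Q/Q_0$. ∎

**Lemma 1.4.** *If no value occurs more than $D$ times among $t$ positive integers, then their product is at least $(t/eD)^t$.*

*Proof.* The $i$-th smallest is at least $i/D$, and $t!\ge(t/e)^t$. ∎

## §2. Split primes

The first lemma is a variant of the Bombieri sets of [GLP, §2].

**Lemma 2.1.** *Fix $0\le a<\rho$. For every large $y$ there are a prime $f\in(2y^a,4y^a]$ and a multiple $q\in[y^\rho,8y^\rho]$ of $f$ such that at least $y^{1-\rho}/(16\log y)$ primes $p\le y$ satisfy $p\equiv1\pmod q$.*

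*Proof.* Consider the products $q=fq'$, with $f$ as above and $q'$ an integer in $(y^{\rho-a},2y^{\rho-a}]$. There are $\gg y^\rho/\log^2y$ distinct such products. If all of them had $\pi(y;q,1)<\pi(y)/2\varphi(q)$, then
$$\sum_{q\le8y^\rho}\Big|\pi(y;q,1)-\frac{\pi(y)}{\varphi(q)}\Big|\gg\frac{y}{\log^3y}.$$
Since $\rho<\frac12$, this contradicts the Bombieri–Vinogradov theorem [Da]. ∎

We also need quadratic extensions with a prescribed signature in which many of these primes split. The use of a Pisot number to fix the signature follows [BL1].

**Lemma 2.2.** *Let $k$ be totally real of degree $d$, with a chosen real place $v_1$. Let $y$ be an integer, and let $\mathcal S$ be a set of places whose norms are odd primes at most $y$. Given signs $\epsilon_1,\epsilon$, there is $\theta\in\mathcal O_k$ such that:*

**(i)** *$\theta$ has sign $\epsilon_1$ at $v_1$ and sign $\epsilon$ at the other real places;*

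**(ii)** *$|\mathrm N\theta|\le(8y)^dD_k$;*

**(iii)** *$\theta$ is a non-zero square modulo at least one sixth of the places in $\mathcal S$.*

*If $\epsilon_1=\epsilon$, we may take $\theta\in\mathbb Z$, and $k$ need not be totally real.*

*Proof.* Let $b$ run over the integers in $(y,2y]$. If $\epsilon_1=\epsilon$ or $d=1$, consider $\theta=\epsilon_1b$.

Otherwise, Minkowski's theorem gives a non-zero $\alpha\in\mathcal O_k$ with $|\alpha|\le\frac12$ at the places other than $v_1$, and $|\alpha|\le2^{d-1}\sqrt{D_k}$ at $v_1$. Since $|\mathrm N\alpha|\ge1$, we have $|\alpha|\ge2$ at $v_1$. Consider $\theta=\epsilon(b-2y\alpha^2)$.

In both cases (i) and (ii) hold for every $b$. At a place of norm $p$ in $\mathcal S$, the element $\theta$ is a non-zero square for at least $\lfloor y/p\rfloor\frac{p-1}2\ge\frac y6$ values of $b$. Averaging over $b$ gives (iii). ∎

## §3. Proof of the lower bound over cyclotomic fields

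**Proposition 3.1.** *Let $k_0$ be totally real of degree $d$. Let $\mathcal P$ be a set of odd primes $p\le y$ that split completely in $k_0$. Then there is a lattice $G(k)\cap P$ in $H$, with $P$ principal, such that:*

**(i)** *its degree is at most $2d$, and its covolume is at most $(D_{k_0}y^d)^C$;*

**(ii)** *there are at least $d|\mathcal P|/36$ places $v$ with $q_v\in\mathcal P$ at which $G$ is split and $P_v$ is hyperspecial.*

*Proof.* If $H$ is real, put $k=k_0$. If $H$ is complex, put $k=k_0(\sqrt\theta)$, with $\theta$ from Lemma 2.2 negative at $v_1$ only. In the second case $k$ has exactly one complex place.

At each archimedean place of $k$ we want a prescribed form: $H$ at $v_1$, and the compact form elsewhere. If all these are inner forms of the split group, put $l=k$. Otherwise use Lemma 2.2 to choose $l=k(\sqrt{\theta'})$, with $\theta'$ negative exactly at the real places where the prescribed form is outer. At least $d|\mathcal P|/36$ places of $k$ with norm in $\mathcal P$ split in $l$, and $D_l\le(D_{k_0}y^d)^C$.

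Let $G_0$ be the quasi-split group defined by $l/k$ and, if $l\neq k$, a diagram automorphism of order two. Let $\overline G_0$ be its adjoint group. For any finite place $v_0$, the map
$$H^1(k,\overline G_0)\longrightarrow\bigoplus_{v\ne v_0}H^1(k_v,\overline G_0)$$
is onto, by [Ko, Theorem 1.2 and Proposition 2.6]. Take $v_0\mid2$. We obtain an inner form $G$ of $G_0$ with the prescribed archimedean forms, which is quasi-split at all finite places except perhaps $v_0$. Choose $P$ hyperspecial wherever possible, and apply Lemma 1.1(iii). ∎

The next proposition is the construction of [GLP, §3], together with a bound on conjugacy. Let $W$ be the Weyl group of $\Phi$.

**Proposition 3.2.** *Let $P$ be principal, and let $y^\rho\le q\le8y^\rho$. Let $\Sigma$ be a set of $t$ places at which $G$ is split, $P_v$ is hyperspecial, and $q_v\le y$ is a prime congruent to $1$ modulo $q$. Put $N_1=(R+\rho^2)rt\log y$. As $t,y\to\infty$, the group $P$ has at least*
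$$\exp\Big((\gamma+o(1))\frac{N_1^2}{(1-\rho)\log y}\Big)\tag{3.1}$$
*open subgroups of index at most $e^{(1+o(1))N_1}$. If $G(k)\cap P$ is a lattice in $H$, then (3.1) also bounds from below the number of conjugacy classes among the resulting lattices.*

*Proof.* For $v\in\Sigma$ choose an Iwahori subgroup $I_v\le P_v$, with pro-$p$ radical $I_v^+$. Then $[P_v:I_v]\le Cy^{Rr}$ and $I_v/I_v^+\cong(\mathbb F_v^\times)^r$. So the group $\prod_\Sigma I_v\times\prod_{v\notin\Sigma}P_v$ maps onto $(\mathbb Z/q)^{rt}$.

Let $j=\lfloor\rho rt\rfloor$. The graphs $V$ of the homomorphisms $(\mathbb Z/q)^{rt-j}\to(\mathbb Z/q)^j$ are $q^{j(rt-j)}$ subgroups of index $q^j$. Their preimages $K_V$ have index at most $(Cy^{Rr})^tq^j=e^{(1+o(1))N_1}$ in $P$. Since $R+\rho^2=2R(1-\rho)$,
$$j(rt-j)\log q\sim\rho^2(1-\rho)r^2t^2\log y=\gamma\,\frac{N_1^2}{(1-\rho)\log y}.$$

Suppose that an element of $H$ conjugates $G(k)\cap K_V$ to $G(k)\cap K_{V'}$. By Zariski density, this inner automorphism of $G$ is defined over $k$. By strong approximation, it carries $K_V$ to $K_{V'}$.

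For $v\in\Sigma$, the group $I_v^+$ is the unique Sylow pro-$p$ subgroup of $K_V\cap G(k_v)$, and also of $K_{V'}\cap G(k_v)$. The automorphism therefore preserves $I_v^+$ and its normalizer $I_v$. It acts on $I_v/I_v^+$ through an element of $W$. Hence $V$ allows at most $|W|^t$ choices of $V'$, and this factor does not affect (3.1). ∎

**Remark.** At one place above $3$ we may replace $P_v$ by its intersection with $1+3M_m(\mathcal O_v)$. This makes all the lattices torsion-free. It multiplies their covolumes by at most $C^{[k:\mathbb Q]}$, which is harmless below.

**Proof of the lower bound in Theorem 2.** It suffices to treat sequences along which $\log\delta/\log N$ tends to a limit $\kappa\in[0,\rho]$. Fix $0<\kappa'<\kappa$ if $\kappa>0$, and put $\kappa'=0$ otherwise. Choose an integer $y$ with
$$y^{1-\rho}\sim N^{1-\kappa'}\log N,\qquad\text{and put}\qquad a=\frac{\kappa'(1-\rho)}{1-\kappa'}.$$
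Then $a<\rho$, because $\kappa'<\rho$. Let $f$, $q$ and the set $\mathcal P$ of primes be given by Lemma 2.1.

Let $k_0$ be the real subfield of $\mathbb Q(\zeta_f)$. Every prime in $\mathcal P$ splits completely in $k_0$. Its degree $d=(f-1)/2$ satisfies $N^{\kappa'}\ll d\le N^{\kappa'+o(1)}$, and $d=1$ if $\kappa'=0$. Thus $2d\le\delta$ for large $x$. Since $D_{k_0}\le f^d$, the lattice of Proposition 3.1 has covolume $e^{o(N)}$.

The number of places in Proposition 3.1(ii) is at least $d|\mathcal P|/36\gg N$. So, for fixed $\varepsilon>0$, we can choose $t=O(N/\log N)$ of them with $N_1\sim(1-\varepsilon)N$. Since $(1-\rho)\log y\sim(1-\kappa')\log N$, Proposition 3.2 gives
$$\log L_H(x,\delta)\ge(1-\varepsilon)^2(\gamma+o(1))\frac{N^2}{(1-\kappa')\log N}.$$
Let $\varepsilon\to0$ and $\kappa'\to\kappa$, and note that $\log(N/\delta)\sim(1-\kappa)\log N$. ∎

## §4. Proof of the lower bound for fields of large degree

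For large degrees we use towers, as in [BL1], but we force our primes to split in them. The following construction is standard (compare [TV]).

**Lemma 4.1.** *Let $\mathcal P$ be a set of $s\ge9$ primes. For every power $d$ of $2$, there is a totally real field $k_0$ of degree $d$ in which all primes of $\mathcal P$ split completely, and such that $\log D_{k_0}\le Cds\log s$.*

*Proof.* Let $\mathcal Q$ consist of the first $2s$ primes $\ell\equiv1\pmod4$ outside $\mathcal P$. Consider the Galois group of the maximal totally real pro-$2$ extension of $\mathbb Q$ unramified outside $\mathcal Q$. It has $2s$ generators and, by Shafarevich's bound, at most $2s+1$ relations [NSW, Chapter X].

Divide it by the Frobenius classes of the primes in $\mathcal P$. The quotient has a minimal presentation with $n\ge s$ generators and at most $n+s+1\le n^2/4$ relations. By the Golod–Shafarevich theorem it is infinite, so it has an open subgroup of index $d$. The corresponding field is tamely ramified, so its root discriminant is at most $\prod_{\ell\in\mathcal Q}\ell\le s^{Cs}$. ∎

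**Proof of the lower bound in Theorem 3(a).** Put $T=N/\delta$. As $L_H(x,\delta)$ increases with $\delta$, we may assume that $T$ exceeds a large constant.

Let $s=\lfloor\eta T/\log T\rfloor$, where $\eta>0$ is a small constant, and let $y=s^2$. Since $2(1-\rho)>1$, Lemma 2.1 with $a=0$ supplies $q$ and a set $\mathcal P$ of $s$ primes. Apply Lemma 4.1 with $\delta/4<d\le\delta/2$. Then apply Propositions 3.1 and 3.2 with $t=\lfloor ds/36\rfloor$.

The logarithm of the covolume of each resulting lattice is at most $Cds\log s\le C\eta N$. This is at most $N$ if $\eta$ is small enough. The logarithm of the number of classes is at least $ct^2\log y\gg N^2/\log T$. ∎

**Proof of the lower bound in Theorem 4.** Put $N=\log n$ and $T=N/d$, and choose $y$ with $y^{1-\rho}\sim T\log T$. Lemma 2.1 gives a set $\mathcal P$ of $\gg T$ primes. By weak approximation, some field $k$ of degree $d$ has all of them split completely. This field has $\gg N$ places above $\mathcal P$. Apply Proposition 3.2 to $P=\prod G(\mathcal O_v)$, with $N_1\sim(1-\varepsilon)N$, and let $\varepsilon\to0$. ∎

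## §5. From parahoric subgroups to tori

We now turn to the upper bounds. The following inequality explains the constant $R$. For finite Chevalley groups an inequality of this kind is a main step of [LN]. We need it for all parahoric subgroups, with the volume factor included. Let $\Psi_j$ be the $j$-th cyclotomic polynomial, and let $O_p$ denote the largest normal $p$-subgroup or pro-$p$ subgroup.

**Proposition 5.1.** *Let $v\mid p$, let $E\le M_v(\mathbb F_v)$, and put $F=E/O_p(E)$. Then $F$ embeds in $GL_m(\overline{\mathbb F}_v)$. Let $A$ be an abelian normal subgroup of $F$ of order prime to $p$. There is a product $Z$ of at most $r$ cyclic groups, of orders $\Psi_j(q_v)$ with $j$ bounded, such that:*

**(i)** *a subgroup of bounded index in $A$ embeds in $Z$;*

**(ii)** *$e_v\,[M_v(\mathbb F_v):E]\ge c|Z|^R$.*

*Proof.* Write $M=M_v$ and $q=q_v$. Choose a parabolic $\mathbb F_q$-subgroup of $M$ that is minimal among those containing $E$, and let $L$ be a Levi subgroup of it.

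By the Borel–Tits theorem [BT], the normalizer of a non-trivial $p$-subgroup of $L(\mathbb F_q)$ lies in a proper parabolic $\mathbb F_q$-subgroup of $L$. So, by minimality, the image of $E$ in $L(\mathbb F_q)$ has no non-trivial normal $p$-subgroup. This image is therefore $F$, and
$$|E|\le q^{(\dim M-\dim L)/2}|F|.$$

The group $A$ is diagonalizable and $F$ permutes its weight spaces. Hence $[F:C_F(A)]\le m!$. The centralizer $C_L(A)$ is the intersection of $L$ with a linear space, so it has boundedly many components. Its identity component $Y$ is reductive. Let $\mathcal T$ be the connected centre of $Y$, and put $a=\dim\mathcal T$. Since $A\cap Y$ is central in $Y$, the index of $A\cap\mathcal T$ in $A$ is bounded.

The torus $\mathcal T$ contains the connected centre of $L$. Hence $L'=C_M(\mathcal T)$ satisfies $Y\subseteq L'\subseteq L$. It follows that $|F|\le Cq^{\dim L'}$, and so
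$$|E|\le Cq^{(\dim M+\dim L')/2}.\tag{5.1}$$

We claim that each simple component of $L'$ has Coxeter number at most $h$. Its Weyl group is a reflection subgroup of the relative Weyl group of $G$ over the maximal unramified extension of $k_v$ [Ti]. If $G$ splits over that extension, the relative Weyl group is $W$. Otherwise it has the following type:

| type of $\Phi$ | relative Weyl group |
|---|---|
| $A_r$ | $B_n$, with $2n\le r+1$ |
| $D_r$ | $B_{r-1}$, or $G_2$ if $r=4$ |
| $E_6$ | $F_4$ |

Each of these has Coxeter number at most $h$. Passing to an irreducible reflection subgroup does not increase the Coxeter number, as one sees by comparing the heights of the highest roots. This proves the claim.

The semisimple rank of $L'$ is at most $r-a$. Therefore $\dim L'\le r+h(r-a)=\dim G-2Ra$, and (5.1) gives
$$e_v\,[M(\mathbb F_q):E]=\frac{q^{(\dim G+\dim M)/2}}{|E|}\ge cq^{Ra}.$$

Finally, $\mathcal T(\mathbb F_q)\cong X/(q\tau-1)X$, where $X\cong\mathbb Z^a$ and $\tau$ has finite order. There are finitely many such pairs $(X,\tau)$ up to isomorphism. So $X$ has a submodule of bounded index of the form $\bigoplus\mathbb Z[\zeta_j]$, with $\sum\varphi(j)=a$. Put
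$$Z=\bigoplus\mathbb Z[\zeta_j]/(q\zeta_j-1)=\bigoplus\mathbb Z/\Psi_j(q).$$
Then $|Z|\le Cq^a$, which gives (ii). A subgroup of bounded index in $\mathcal T(\mathbb F_q)$ is a quotient of $Z$, hence isomorphic to a subgroup of $Z$. This gives (i). ∎

## §6. From $G$ to abelian groups

In this section $G$ is any simply connected group of type $\Phi$, over a field $k$ of degree at most $d$, and $P$ is principal. We put
$$x=e^N,\qquad T=N/d,\qquad\text{and assume that } T\to\infty.$$
A quantity is called *small* if its logarithm is $o(N^2/\log T)$. All estimates are uniform in $k$, $G$ and $P$. Note that $x^{Cd\log T}$ is small.

**Proposition 6.1.** *Up to a small factor, the number of open $K\le P$ with $w(K)\le x$ is at most the number of subgroups of order at most $u$ in some group $Z=\prod\mathbb Z/z_i$. Here no value occurs more than $Cd$ times among the $z_i$, and $u|Z|^R\le x^{1+o(1)}$.*

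The proof occupies the rest of the section. We first bound the set of places that matter.

Choose $C_0$ so large that the following standard facts hold when $q_v>C_0$.

- If $P_v$ is not hyperspecial, then $e_v\ge q_v^{1/3}$.
- If $P_v$ is hyperspecial, then it is topologically perfect. The quotient $S_v$ of $M_v(\mathbb F_v)$ by its centre is non-abelian simple, and has no proper subgroup of index less than $q_v$.

In the second case $S_v$ is a quotient of every non-trivial finite quotient of $P_v$. So every proper open subgroup of $P_v$ has index at least $q_v$.

Let $\Sigma=\Sigma(K)$ be the set of $v$ such that $q_v\le C_0$, or $P_v$ is not hyperspecial, or $P_v\not\subseteq K$. We regard $K$ as a subgroup of $\prod_{v\in\Sigma}P_v$.

**Lemma 6.2.** *If $w(K)\le x$, then $\prod_{v\in\Sigma}q_v\le x^C$.*

*Proof.* The places with $q_v\le C_0$ contribute at most $C^d$. The other non-hyperspecial places contribute at most $x^3$. Of the remaining places, those at which $K$ does not project onto $P_v$ contribute at most $x$. Let $\Sigma'$ be what is left of $\Sigma$.

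Let $\overline K$ be the image of $K$ in
$$\prod_{\Sigma'}S_v\times\prod_{\Sigma\setminus\Sigma'}M_v(\mathbb F_v).$$
We claim that $\overline K$ contains no $S_v$ with $v\in\Sigma'$. Suppose it does. The kernel of the map is prosoluble. So the intersection of the closed derived series of the preimage of $S_v$ in $K$ lies in $P_v$ and maps onto $S_v$. It is normal in $K$, hence in $P_v$. As $P_v$ is perfect, it equals $P_v$. This contradicts $P_v\not\subseteq K$.

The projection of $\overline K$ to $\prod_{\Sigma'}S_v$ is subdirect, so it is a product of diagonal subgroups. Its normal subgroup $\overline K\cap\prod_{\Sigma'}S_v$ is a product of some of these. By the claim, each of those involves at least two factors. Hence $[P:K]\ge\prod_{\Sigma'}|S_v|^{1/2}$. ∎

There are at most $x^{2C}\zeta(2)^d$ ideals of norm at most $x^C$. So the number of choices for $\Sigma$ is small. Fix $\Sigma$, and put $t=|\Sigma|$. Each norm is shared by at most $d$ places, so Lemmas 1.4 and 6.2 give
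$$t\le CN/\log T.\tag{6.1}$$
In particular, $C^{t^2}$ is small and $C^t=x^{o(1)}$.

Let $E_v$ be the image of $K$ in $M_v(\mathbb F_v)$. By Lemma 1.2 there are at most $\prod_\Sigma|M_v(\mathbb F_v)|^{Cd}\le x^{Cd}$ choices for the $E_v$. Fix them. Let $U_v$ be the preimage of $E_v$ in $P_v$, and put
$$F_v=E_v/O_p(E_v)=U_v/O_p(U_v),\qquad F=\prod_{v\in\Sigma}F_v.$$
Then $|F|\le x^C$, and the image $Q$ of $K$ in $F$ is subdirect.

**Lemma 6.3.** *Given $Q$, the number of choices for $K$ is small.*

*Proof.* The kernel of $\prod U_v\to F$ is $\mathcal N=\prod_p\mathcal N_p$, where $\mathcal N_p$ is a pro-$p$ group. Write $X=K\cap\mathcal N=\prod X_p$ and $n_p=[\mathcal N_p:X_p]$, so that $\prod n_p\le x$. By Lemma 1.2, each open subgroup of $\mathcal N_p$ has at most $p^{Cd}$ maximal subgroups. Hence there are at most $x^{Cd}$ choices for $X$. Fix $X$.

Let $Y=\prod Y_p$ be the normalizer of $X$ in $\mathcal N$. Then $KY$ is the normalizer of $X$ in the preimage of $Q$, so it is known. Moreover, $K/X$ is a complement to $Y/X$ in $KY/X$.

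*Claim. Each $Y_p/X_p$ has a $KY$-invariant series whose factors are abelian, with ranks summing to at most $Cd\log T$.*

Let $J$ be the product of the groups $G(k_v)\cap GL_m(\mathcal O_v)$ over the places $v\in\Sigma$ above $p$. Each of these groups is compact and contains $P_v$. It is therefore a parahoric subgroup in which $P_v$ has index at most $q_v^C$. So $[J:X_p]\le x^C$.

Let $J(i)$ be the congruence subgroup of level $p^i$ in $J$. For $i\ge2$ we have $J(i)=\exp(p^i\mathfrak L)$, where $\mathfrak L$ is the lattice of integral matrices in the Lie algebra of $J$. Thus $J(i)/J(i+1)$ is elementary abelian of rank at most $Cd$, and the $p$-th power map carries it isomorphically onto $J(i+1)/J(i+2)$.

Let $c_i$ be the codimension of the image of $X_p\cap J(i)$ in $J(i)/J(i+1)$. Then $c_2\ge c_3\ge\cdots$ and $p^{c_2+c_3+\cdots}\le x^C$. Hence
$$c_i\le\min(Cd,\ CN/i).$$

Consider the subgroups $(Y_p\cap J(i))X_p$ for $i=2,4,8,\dots$. The factor between the terms $i$ and $2i$ is a section of
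$$J(i)\big/(X_p\cap J(i))\,J(2i),$$
which is abelian of rank $c_i$. These ranks sum to at most $Cd\log T$. The quotient of $Y_p$ by the first term has order at most $p^{Cd}$, and there we use the derived series. This proves the claim.

We now choose the complement one factor $B$ at a time. At each step there are at most $|Z^1(Q,B)|$ choices. If $B$ belongs to the prime $p$, the action on it comes from a closed subgroup of $\prod_{v\mid p}P_v$. By Lemmas 1.2 and 1.3,
$$|Z^1(Q,B)|\le|B|^{Cd}\,|Q|_p^{\,\mathrm{rank}\,B},$$
where $|Q|_p$ is the $p$-part of $|Q|$. The product over all factors and all $p$ is at most $x^{Cd}|Q|^{Cd\log T}$, which is small. ∎

We apply the theorem of Larsen and Pink [LP, Theorem 0.2] to $F_v\le GL_m(\overline{\mathbb F}_v)$. Since $O_p(F_v)=1$, it gives normal subgroups $A_v\le F_v'$ of $F_v$ such that:

- $A_v$ is abelian of order prime to $p$;
- $F_v'/A_v$ is a product of simple groups of Lie type;
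- $[F_v:F'_v]\le C_1$, where we may take the constant $C_1\ge m!$.

The number of simple factors is bounded. Indeed, each has order divisible by one of the primes $2,3,5$ other than $p$, and $\ell$-subgroups of $F_v$ are $2m$-generated for $\ell\neq p$.

Let $D_v$ be the product of those simple factors whose order exceeds $C_1$. Put
$$A=\prod A_v,\qquad \overline F=F/A,\qquad D=\prod D_v.$$
Then $|\overline F/D|\le C^t$, and every composition factor of $\overline F/D$ has order at most $C_1$.

**Lemma 6.4.** *Given $B=Q\cap A$, the number of choices for $Q$ is small.*

*Proof.* Let $\overline Q$ be the image of $Q$ in $\overline F$. All composition factors of $\overline Q/(\overline Q\cap D)$ have order at most $C_1$. So $\overline Q\cap D$ projects onto each $D_v$, and it is a product of diagonal subgroups of $D$. It is specified by a partition of at most $Ct$ simple factors, together with isomorphisms between the factors in each part. This gives at most $(Ct)^{Ct}x^C$ choices.

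The image of $\overline Q$ in $\overline F/D$ can be chosen in at most $C^{t^2}$ ways. These data determine $\overline Q$. Indeed, $\overline Q\cap D$ is self-normalizing in $D$, so $\overline Q$ is its normalizer in $\overline QD$.

Given $\overline Q$ and $B$, there are at most $|Z^1(\overline Q,A/B)|$ choices for $Q$. The module $A/B$ has a series whose factors $B_v$ are quotients of the $A_v$. Each $B_v$ has rank at most $m$, and $\overline Q$ acts on it through a group of order at most $m!$. The kernel of this action contains the perfect group $\overline Q\cap D$, so its abelianization has order at most $C^t$. By Lemma 1.3,
$$|Z^1(\overline Q,A/B)|\le\prod_{v\in\Sigma}|B_v|^CC^{t}\le x^CC^{t^2}.\qquad∎$$

**Proof of Proposition 6.1.** It remains to count the subgroups $B$ of $A$. Let $Z_v$ be given by Proposition 5.1 for $E_v$ and $A_v$, and put $Z=\prod_\Sigma Z_v$. Then
$$x\ge w(K)\ge[A:B]\prod_{v\in\Sigma}e_v\,[M_v(\mathbb F_v):E_v]\ge c^t\,[A:B]\,|Z|^R.$$
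So $[A:B]\le u$, where $u|Z|^R=c^{-t}x=x^{1+o(1)}$.

A subgroup $A'$ of index at most $C^t$ in $A$ embeds in $Z$. The group $B$ is determined by $B\cap A'$, by its image in $A/A'$, and by a homomorphism from that image to $A'/(B\cap A')$. The last two can be chosen in at most $C^{t^2}$ ways.

By duality, $A'$ has as many subgroups of index at most $u$ as of order at most $u$. The latter may be regarded as subgroups of $Z$.

Finally, each $\Psi_j$ is strictly increasing on $[2,\infty)$, and at most $d$ places have a given norm. So no order occurs more than $Cd$ times among the cyclic factors of $Z$. ∎

## §7. Counting subgroups of abelian groups

The next theorem extends [GLP, Theorem 7.3], in which the multiplicity $D$ is fixed. We keep the idea of essential layers from that proof, and replace its rearrangement arguments by concavity.

**Theorem 7.1.** *Let $Z=\mathbb Z/z_1\times\cdots\times\mathbb Z/z_t$, where no value occurs more than $D$ times among the $z_i$. Suppose that $u|Z|^R\le e^N$ and that $T=N/D\to\infty$. Then the number of subgroups of $Z$ of order at most $u$ is at most*
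$$\exp\Big((\gamma+o(1))\frac{N^2}{\log T}\Big).$$

*Proof.* For a prime power $n$, let $\lambda_n$ be the number of $i$ with $n\mid z_i$. For a subgroup $B$, define $\nu_n\le\lambda_n$ in the same way from a cyclic decomposition of $B$. With $\Lambda$ the von Mangoldt function,
$$\sum\Lambda(n)\lambda_n=\log|Z|,\qquad\sum\Lambda(n)\nu_n=\log|B|.$$

There are at most $|Z|$ possible sequences $(\nu_n)$. By [GLP, Propositions 6.2 and 6.3], each belongs to at most $|Z|e^S$ subgroups, where
$$S=\sum\Lambda(n)\,\nu_n(\lambda_n-\nu_n).$$
It therefore suffices to bound $S$.

Fix $\varepsilon>0$, and call $n$ *essential* if $\lambda_n\ge\varepsilon N/\log T$. The other $n$ contribute at most $\varepsilon N^2/\log T$ to $S$. We may suppose that some $n$ is essential, so that $t\ge\varepsilon N/\log T$. Let $\sum'$ denote a sum over the essential $n$, and put
$$E={\sum}'\Lambda(n)\lambda_n,\qquad \sigma E={\sum}'\Lambda(n)\nu_n,\qquad E=\tau\log|Z|.$$
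Then $0\le\sigma,\tau\le1$ and
$$(R+\sigma\tau)\log|Z|\le N.\tag{7.1}$$

Let $v$ be the least common multiple of the essential $n$. A prime power dividing an essential $n$ is essential, so
$$\log v={\sum}'\Lambda(n)\le\varepsilon^{-1}\log T.$$
Hence $v$ has $T^{o(1)}$ divisors. It follows that no value occurs more than $DT^{o(1)}$ times among the numbers $z_i/\gcd(z_i,v)$. The logarithm of their product is $\log|Z|-E$. Since $t/D\ge\varepsilon T/\log T$, Lemma 1.4 gives
$$(1-\tau)\log|Z|\ge(1-o(1))\,t\log T.\tag{7.2}$$

Put $s_n=\nu_n/\lambda_n$. Using $\lambda_n\le t$ and the concavity of $s(1-s)$, we obtain
$${\sum}'\Lambda(n)\nu_n(\lambda_n-\nu_n)\le t{\sum}'\Lambda(n)\lambda_ns_n(1-s_n)\le tE\,\sigma(1-\sigma).$$
By (7.1) and (7.2), this is at most
$$(1+o(1))\,\frac{\sigma(1-\sigma)\tau(1-\tau)}{(R+\sigma\tau)^2}\cdot\frac{N^2}{\log T}.$$

To bound the first fraction, put $z=\sqrt{\sigma\tau}$. Then $(1-\sigma)(1-\tau)\le(1-z)^2$, so the fraction is at most $\big(z(1-z)/(R+z^2)\big)^2$. This is at most $\gamma$, because
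$$\rho(R+z^2)-2Rz(1-z)=\frac R\rho(z-\rho)^2\ge0.$$
Letting $\varepsilon\to0$ completes the proof. ∎

## §8. End of proofs of Theorems 2, 3 and 4

Proposition 6.1 and Theorem 7.1 give the following uniform estimate.

**Theorem 8.1.** *Let $G$ be simply connected of type $\Phi$ over a field of degree at most $d$, and let $P$ be principal. As $\frac{\log x}{d}\to\infty$, the number of open subgroups $K\le P$ with $w(K)\le x$ is at most*
$$\exp\Big((\gamma+o(1))\frac{(\log x)^2}{\log\big(\frac{\log x}{d}\big)}\Big).$$

**Theorem 4.** Take $P=\prod G(\mathcal O_v)$. By Lemma 1.1(i), a subgroup $K$ of index at most $n$ has $w(K)\le C^dn=n^{1+o(1)}$. So Theorem 8.1 gives the upper bound. The lower bound was proved in §4. ∎

**Theorems 2 and 3.** A congruence lattice of covolume at most $x$ lies in a maximal arithmetic subgroup of $H$. The intersection of that subgroup with $G(k)$ is $G(k)\cap P$ for a principal $P$ [BP, Proposition 1.4]. By a theorem of Belolipetsky [Be], the number of conjugacy classes of maximal arithmetic subgroups of covolume at most $x$ is at most $\exp(CN^{3/2})$. This factor is small.

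If the degree is at most $\delta=o(N)$, then our lattice is $G(k)\cap K$ with $K\le P$, and $w(K)\le C^\delta x=x^{1+o(1)}$ by Lemma 1.1(ii). Theorem 8.1 now gives Theorem 3(b). Together with §3, this proves Theorem 2.

Theorem 3(b) also gives the upper bound in Theorem 3(a) when $N/\delta$ exceeds a constant $T_0$. For the remaining $\delta$, recall that every arithmetic lattice of covolume at most $x$ has degree at most $C_2N$, for a constant $C_2$ ([Be], [BL1]). Hence
$$L_H(x,\delta)\le L_H(x^{C_2T_0},C_2N)\le e^{CN^2}.$$
The lower bound in Theorem 3(a) was proved in §4. ∎

**Corollary 5.** We show that in these groups every lattice is a congruence lattice. A lattice is arithmetic by Margulis' theorem [Ma]. It lies in the commensurator of $G(\mathcal O_k)$, and this is $G(k)$ because $G$ is adjoint. For the types $G_2$, $F_4$ and $E_8$ in higher rank, the congruence kernel is known to be central and dual to the metaplectic kernel (see [PR2]). The metaplectic kernel is trivial, because $v_1$ is real and $G(k_{v_1})$ is not topologically simply connected [PR1]. ∎

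**Corollary 6.** By Theorem 3(a), the total number of classes is at least $e^{c_1N^2}$ for some $c_1>0$. By Theorem 3(b), if $T_1$ is a large enough constant, at most $e^{c_1N^2/2}$ of them have degree at most $N/T_1$. For the others, Lemma 1.1(ii) gives $\log D_k\le C(N+[k:\mathbb Q])\le CT_1[k:\mathbb Q]$. ∎
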